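# Effective equidistribution of expanding translates up to the walls, and for non-horospherical expanding subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kleinbock and Margulis proved that weighted translates of horospherical orbits in the space of lattices equidistribute at a rate governed by the *smallest* weight. We determine the error, up to the value of the exponent, for every base lattice and on the whole closed cone of weights. For an explicitly characterized set of lattices of full measure, the error decays exponentially in the *largest* weight. On the walls of the cone this is an effective Ratner problem for a non-horospherical group. We solve it, with a polynomial rate, for every expanding unipotent subgroup of $\mathrm{SL}_k(\mathbb R)$. This class contains a two-dimensional group for every $k\ge3$.

## 1. Introduction

Let $k=m+n$, $G=\mathrm{SL}_k(\mathbb R)$ and $X=G/\mathrm{SL}_k(\mathbb Z)$, the space of unimodular lattices, with its invariant probability measure $m_X$. Put
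$$H=\Big\{u_Y=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix}\Big\},\qquad g_{\mathbf t}=\operatorname{diag}(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_k}),$$
where $\mathbf t$ lies in the closed cone
$$\mathcal C=\Big\{\mathbf t\in[0,\infty)^k:\ \sum_{i\le m}t_i=\sum_{j>m}t_j\Big\}.$$
Write $|\mathbf t|=\sum_{i\le m}t_i$ and $\lfloor\mathbf t\rfloor=\min_it_i$.

### 1.1. Previous results

Making effective a theorem of Kleinbock and Weiss [KW], Kleinbock and Margulis [KM12, Theorem 1.3] proved that
$$\int_Hf(h)\psi(g_{\mathbf t}hz)\,dh=\int_Hf\int_X\psi+O(e^{-\gamma\lfloor\mathbf t\rfloor})\tag{1.1}$$
for smooth compactly supported $f,\psi$, uniformly for $z$ in a compact set.

This has been extended to multiple correlations [KSW, BG] and to general horospherical subgroups [Shi2]. Following [BHZ], it has also been extended to fractal measures [AG, Z]. These results require the translating element to move away from the walls of the cone. Edwards [E] obtained sharper exponents for the full horospherical subgroup of a flow. For effective equidistribution of long horospherical orbits under Diophantine conditions, see McAdam [Mc].

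For non-horospherical subgroups of semisimple groups, polynomial rates were obtained in low rank by Lindenstrauss, Mohammadi, Wang and Yang [LMW, Y, LMWY]. Lin [L] obtained them in arbitrary dimension for horospherical subgroups of certain maximal semisimple subgroups. For the general expanding subgroups defined below, equidistribution of translates is due to Shah and Weiss [SW] (see also [Shi1, §2]). Their proof uses Ratner's theorem and gives no rate.

### 1.2. New results

Give $\mathfrak g=\operatorname{Lie}G$ the Hilbert–Schmidt norm, $G$ the associated right-invariant metric, and $X$ the quotient metric. Let $\|\psi\|_{\rm Lip}$ be the supremum norm plus the Lipschitz constant.

Let $W$ be a connected unipotent subgroup with Lie algebra $\mathfrak w$, and put $W(\rho)=\exp\{v\in\mathfrak w:\|v\|\le\rho\}$. Call $f:W\to\mathbb R$ *regular* if it is bounded, compactly supported, and
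$$\int_W|f(\exp(v)h)-f(h)|\,dh\ll_f\|v\|\qquad(v\in\mathfrak w).$$
Functions in $C_c^1(W)$ are regular, and so is the indicator of $W(1)$.

For $z\in X$, let $\mathcal P(z)$ be the set of nonzero vectors $v_1\wedge\dots\wedge v_j$ with $v_i\in z$ and $1\le j<k$. Let $\lambda(z)=\min_{w\in\mathcal P(z)}\|w\|$. By Minkowski's theorem $\lambda(z)\ll1$. Define
$$\mathcal E_f(g,z)=\sup_{\|\psi\|_{\rm Lip}\le1}\Big|\int_Wf(h)\psi(ghz)\,dh-\int_Wf\int_X\psi\Big|,\qquad \Delta_W(g,z)=\inf_{w\in\mathcal P(z)}\ \sup_{h\in W(1)}\|ghw\|.$$

**Theorem 1.** *There are $\gamma,A>0$, depending only on $k$, such that for every regular $f$ on $H$ with $\int f\ne0$, every $\mathbf t\in\mathcal C$ and every $z\in X$,*
$$\big(1+\Delta_H(g_{\mathbf t},z)\big)^{-A}\ \ll_f\ \mathcal E_f(g_{\mathbf t},z)\ \ll_f\ \big(1+\Delta_H(g_{\mathbf t},z)\big)^{-\gamma}.$$
*The upper bound also holds when $\int f=0$.*

To make this concrete, let $z^*$ be the dual lattice, and put
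$$\delta(v)=\min_{i\le m}|v_i|+\sum_{j>m}|v_j|,\qquad \delta^*(v)=\sum_{i\le m}|v_i|+\min_{j>m}|v_j|.$$
Call $z$ *irrational* if $\delta>0$ on $z\setminus\{0\}$ and $\delta^*>0$ on $z^*\setminus\{0\}$. Call it *Diophantine* if these values are at least $c\|v\|^{-\kappa}$ for some $c,\kappa>0$. Almost every lattice is Diophantine, by Borel–Cantelli. So is the normalized Minkowski lattice of any totally real field of degree $k$.

**Corollary 2.** *Let $f$ be regular on $H$ with $\int f\ne0$.*

1. *For all $\mathbf t\in\mathcal C$ and $z\in X$, $\ \mathcal E_f(g_{\mathbf t},z)\ll_f\lambda(z)^{-1}e^{-\gamma\lfloor\mathbf t\rfloor}$. This contains (1.1).*
2. *$\mathcal E_f(g_{\mathbf t},z)\to0$ as $|\mathbf t|\to\infty$ in $\mathcal C$ if and only if $z$ is irrational.*
3. *There is $\gamma'>0$ with $\mathcal E_f(g_{\mathbf t},z)\ll_{f,z}e^{-\gamma'|\mathbf t|}$ on all of $\mathcal C$ if and only if $z$ is Diophantine.*

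If $\min(m,n)=1$, all of $H$ is expanded, and the upper bound in Theorem 1 is within reach of horospherical methods. The essentially new case is $m,n\ge2$. For example, $\mathbf t=(t,0,\dots,0,t)$ expands only the first row and the last column of $Y$. This subgroup contains no nontrivial horospherical subgroup and lies in no proper semisimple subgroup (Remark 3.3).

**Definition** (cf. [Shi1]). Let $a_t=\exp(tZ)$ with $Z\in\mathfrak g$ diagonal. Let $U\ne\{e\}$ be a connected unipotent subgroup whose Lie algebra $\mathfrak u$ is spanned by eigenvectors of $\operatorname{ad}Z$ with positive eigenvalues. The pair $(a_t,U)$ is *expanding* if the following holds.

> **(E)** In every finite-dimensional representation of $G$, each $U$-fixed eigenvector of $Z$ with eigenvalue $\le0$ is $G$-fixed.

Such pairs arise from the epimorphic subgroups of Bien and Borel [BB]. Two examples are verified in §7.

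* Let $\Sigma\subset\{1,\dots,m\}\times\{m+1,\dots,k\}$ be the edge set of a connected graph on $\{1,\dots,k\}$. Then $H_\Sigma=\exp\langle E_{ij}:(i,j)\in\Sigma\rangle$ is expanding for a suitable $Z$.
* For $k\ge3$ and $N=\sum_iE_{i,i+1}$, the two-dimensional group $\exp(\mathbb RN+\mathbb RN^2)$ is expanding for a suitable $Z$.

**Theorem 3.** *Let $(a_t,U)$ be expanding. There is $\gamma>0$ such that the following hold for all $t\ge0$ and $z\in X$.*

1. *For regular $f$ on $U$, $\ \mathcal E_f(a_t,z)\ll_f\lambda(z)^{-1}e^{-\gamma t}$.*
2. *With $U_t=a_tU(1)a_{-t}$,*
$$\Big|\frac1{\operatorname{vol}U_t}\int_{U_t}\psi(uz)\,du-\int_X\psi\Big|\ll\|\psi\|_{\rm Lip}\Big(\inf_{w\in\mathcal P(z)}\sup_{u\in U_t}\|uw\|\Big)^{-\gamma}.$$
3. *Suppose $U=H_\Sigma$ and $\mathbf t=\sum_{(i,j)\in\Sigma}c_{ij}(e_i+e_j)$ with all $c_{ij}\ge t$. Then $\mathcal E_f(g_{\mathbf t},z)\ll_f\lambda(z)^{-1}e^{-\gamma t}$ for regular $f$ on $H_\Sigma$.*

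Part 1 makes the Shah–Weiss theorem effective on $X$. Part 2 is a polynomially effective Ratner theorem for $U$. Part 3 is a version of (1.1) in which only $m+n-1$ of the $mn$ entries of $Y$ need to be integrated. We do not compute or optimize any of the exponents.

All the upper bounds come from one criterion. Let $X_\eta$ be the set of $x\in X$ such that $v\mapsto\exp(v)x$ is injective on $\{\|v\|\le\eta\}$. Norms of measures are total variation norms.

**Theorem 4.** *Let $(a_t,U)$ be expanding and let $\alpha>0$. There is $\gamma>0$ with the following property. Let $C_0,T\ge1$, and let $\mu$ be a probability measure on $X$. Suppose that for all $t\in[0,T]$ the measure $\mu_t=(a_{-t})_*\mu$ satisfies*

* **(I)** $\|u_*\mu_t-\mu_t\|\le C_0e^{-T}$ *for all $u\in U(1)$;*
* **(N)** $\mu_t(X\setminus X_\eta)\le C_0\eta^\alpha$ *for all $0<\eta<1$.*

*Then $\big|\int\psi\,d\mu-\int\psi\,dm_X\big|\le Ce^{-\gamma T}\|\psi\|_{\rm Lip}$, where $C$ depends only on the pair, $\alpha$ and $C_0$.*

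### 1.3. Method

We show that $\mu$ has nearly full dimension at a scale $e^{-cT}$, and then use mixing. To bound the dimension, we choose a time $t$ and a convex body $L\subset\mathfrak g$ at which $\mu_t$ is as concentrated as possible, after subtracting a quadratic penalty. Submodularity forces $L$ to be almost $U$-invariant. Condition (E) then forces $L$ to be almost a ball, and (I) controls its radius. It follows that passing to a smaller scale creates almost no new concentration. No closing lemma or sum-product theorem is needed.

The passage from large dimension to equidistribution follows the scheme of [BFLM, LMW]. Submodularity was used in related problems by Bénard and He [BH] and by Lin [L]. The extremal argument is modelled on the uniqueness of Harder–Narasimhan filtrations. The use of (E) is suggested by the entropy method of Margulis and Tomanov [MT].

## 2. Quoted facts

**Mixing.** There is $\kappa_0\in(0,1/2)$ such that, whenever $\int_X\psi=0$,
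$$\Big|\int_X\psi(gx)\psi(x)\,dm_X\Big|\ll\|g\|^{-2\kappa_0}\|\psi\|_{\rm Lip}^2.\tag{2.1}$$
With a Sobolev norm of some order $l$, this is [KM12, Theorem 2.1]. To obtain (2.1), convolve $\psi$ with a bump function of radius $\eta$. This changes $\psi$ by $O(\eta\|\psi\|_{\rm Lip})$ and gives Sobolev norm $O(\eta^{-l}\|\psi\|_\infty)$. Then take $\eta$ to be a small negative power of $\|g\|$.

**Nondivergence** ([KM98, Theorem 5.2], combined with the injectivity radius bound [KM12, Proposition 3.5]). There is $\alpha=\alpha(k)>0$ such that, if $\Delta_W(g,z)\ge1$, $\rho\ge1$ and $0<\eta<1$, then
$$\operatorname{vol}\{h\in W(\rho):ghz\notin X_\eta\}\ll_k\eta^\alpha\operatorname{vol}W(\rho).\tag{2.2}$$
The cited theorem applies because $v\mapsto g\exp v$ is a polynomial of degree $<k$ on $\mathfrak w$, and Haar measure on $W$ is Lebesgue measure in these coordinates.

**Remez inequality** [BrG]. Let $\phi$ be a polynomial of degree $\le l$ on a convex body $\Omega\subset\mathbb R^s$, and let $\Omega'\subset\Omega$ have positive measure. Then
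$$\sup_\Omega|\phi|\le(4s|\Omega|/|\Omega'|)^l\sup_{\Omega'}|\phi|.$$
Applying linear functionals gives the same inequality for polynomials with values in any normed space.

**Łojasiewicz inequality** [BM, Theorem 6.4]. Let $\Theta,\Xi\ge0$ be real-analytic functions on a compact analytic manifold, and suppose $\Theta$ vanishes wherever $\Xi$ does. Then $\Theta\ll\Xi^{\kappa}$ for some $\kappa>0$.

## 3. Convex bodies

Until the end of §6, fix an expanding pair. In §§3–5, implied constants depend only on this pair.

Let $d=\dim G\ge3$, and let $B$ be the closed unit ball of $\mathfrak g$. Normalize Lebesgue measure by $|B|=1$. A *body* is a compact, convex, symmetric subset of $\mathfrak g$ with nonempty interior. Write $gL=\operatorname{Ad}(g)L$, so that $|gL|=|L|$. We use two elementary facts.

**(B1)** If $L\subset L'$, then $L'$ is covered by $O(|L'|/|L|)$ translates of $L/4$ centred in $L'$. Moreover $L'\subset O(|L'|/|L|)\,L$.

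Both statements follow by packing disjoint translates of a multiple of $L$ into $2L'$.

**(B2)** $|L\cap L'|\,|L+L'|\asymp|L|\,|L'|$.

Indeed, $|L||L'|=\int_{L+L'}|L\cap(v+L')|\,dv$. The integrand is at most $2^d|L\cap L'|$ everywhere, and at least $2^{-d}|L\cap L'|$ on $(L+L')/2$.

Let $e^{\ell_1(L)}\ge\dots\ge e^{\ell_d(L)}$ be the semi-axes of the John ellipsoid $L_0$ of $L$. Recall that $L_0\subset L\subset\sqrt d\,L_0$ and that $L\mapsto L_0$ commutes with invertible linear maps. If $L\subset e^bL'$, then $\ell_j(L)\le\ell_j(L')+b+O(1)$. Define
$$V(L)=\sum_j\ell_j(L),\qquad Q(L)=\sum_j\ell_j(L)^2,\qquad P(L)=Q(L)-\frac{V(L)^2}{2d}.$$
Then $V(L)=\log|L|+O(1)$ and $P\ge Q/2$. For large $r$, let $\mathcal K_r$ be the set of bodies with
$$e^{-r/4}B\subset L\subset e^{r/4}B.$$
Given bodies $L_1,L_2$, write $L_\cap=L_1\cap L_2$ and $L_+=3(L_1+L_2)$.

**Lemma 3.1.** *Let $L_1,L_2\in\mathcal K_r$ have equal volume, and let $\zeta=\log(|L_1|/|L_\cap|)$. Then*
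$$P(L_\cap)+P(L_+)\le P(L_1)+P(L_2)-\zeta^2/d+O(r).$$

*Proof.* For $c\in\mathbb R$ put $L^c=L+e^cB$ and $N_c(L)=\sum_j(\ell_j(L)-c)_+$. Then $\log|L^c|=dc+N_c(L)+O(1)$. We have $L_\cap^c\subset L_1^c\cap L_2^c$ and $L_+^c\subset3(L_1^c+L_2^c)$. So (B2) gives
$$N_c(L_\cap)+N_c(L_+)\le N_c(L_1)+N_c(L_2)+O(1).$$
For each of these four bodies,
$$2\int_{-r}^rN_c(L)\,dc=\sum_j(\ell_j(L)+r)^2=Q(L)+2rV(L)+dr^2.$$
By (B2), $V(L_\cap)=V(L_1)-\zeta+O(1)$ and $V(L_+)=V(L_1)+\zeta+O(1)$. Integrating over $c$ therefore gives
$$Q(L_\cap)+Q(L_+)\le Q(L_1)+Q(L_2)+O(r).$$
Finally, $V(L_\cap)^2+V(L_+)^2=V(L_1)^2+V(L_2)^2+2\zeta^2+O(r)$. ∎

The next lemma is the only use of (E) in the proof of Theorem 4.

**Lemma 3.2.** *There are $c,C>0$ such that, if $s\ge C$ and $uL\subset e^sL$ for all $u\in U(1)$, then*
$$P(a_{-s}L)\le P(L)-cs\big(\ell_1(L)-\ell_d(L)\big)+Cs^2.$$

*Proof.* For a subspace $\mathfrak s\subset\mathfrak g$ of dimension $0<j<d$, let $w_{\mathfrak s}\in\bigwedge^j\mathfrak g$ be a unit Plücker vector, and let $\Pi_{\mathfrak s}$ be the orthogonal projection onto $\mathfrak s$. Let $\pi_{\le0}$ be the projection of $\bigwedge^j\mathfrak g$ onto the sum of the eigenspaces of $Z$ with eigenvalues $\le0$.

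Suppose $\mathfrak s$ is $U$-invariant. Then $w_{\mathfrak s}$ is $U$-fixed, since $U$ is unipotent. Let $w'$ be its nonzero eigencomponent with the least eigenvalue $\chi$. Then $w'=\lim_{t\to\infty}e^{\chi t}a_{-t}w_{\mathfrak s}$, so $w'$ is decomposable and $U$-fixed. If $\chi\le0$, then $w'$ is $G$-fixed by (E), and defines a nonzero proper ideal of the simple algebra $\mathfrak g$. This is impossible, so $\pi_{\le0}w_{\mathfrak s}=0$.

The Łojasiewicz inequality on the Grassmannian now gives $\kappa>0$ such that, for every $\mathfrak s$,
$$\|\pi_{\le0}w_{\mathfrak s}\|^2\ll\Big(\int_{U(1)}\|(1-\Pi_{\mathfrak s})\operatorname{Ad}(u)\Pi_{\mathfrak s}\|_{\rm HS}^2\,du\Big)^{\kappa}.\tag{3.1}$$

Write $\ell_j=\ell_j(L)$, $\ell_j'=\ell_j(a_{-s}L)$, and
$$\tau_j=\ell_j-\ell_{j+1},\qquad\sigma_j=\sum_{i\le j}(\ell_i'-\ell_i).$$
Let $v_1,\dots,v_d$ be orthonormal axes of the John ellipsoid of $L$. The hypothesis gives $|\langle\operatorname{Ad}(u)v_i,v_l\rangle|\ll e^{s-\tau_j}$ for $i\le j<l$ and $u\in U(1)$. By (3.1), the vector $w_j=v_1\wedge\dots\wedge v_j$ satisfies $\|\pi_{\le0}w_j\|\ll e^{\kappa(s-\tau_j)}$.

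Let $c$ be the least positive eigenvalue of $Z$ on $\bigwedge\mathfrak g$, and let $b$ be the largest absolute value of an eigenvalue. Define an operator $\mathsf A$ by $\mathsf Av_i=e^{\ell_i}v_i$. Then $e^{\ell_1'+\dots+\ell_j'}=\|\bigwedge^j(\operatorname{Ad}(a_{-s})\mathsf A)\|$. Splitting off the top eigenvector $w_j$ of $\bigwedge^j\mathsf A$, we get
$$e^{\sigma_j}\le\|a_{-s}w_j\|+e^{bs-\tau_j}\ll e^{-cs}+e^{bs+\kappa(s-\tau_j)}+e^{bs-\tau_j}.$$
So there is a constant $C'$ such that, for large $s$, $\sigma_j\le-cs/2$ whenever $\tau_j\ge C's$.

We always have $|\ell_i'-\ell_i|\le bs$. Hence $\tau_j\sigma_j\le-cs\tau_j/2+O(s^2)$ for every $j<d$. Also $\sigma_d=0$, so $V(a_{-s}L)=V(L)$. Summation by parts gives
$$P(a_{-s}L)-P(L)=2\sum_{j<d}\tau_j\sigma_j+\sum_i(\ell_i'-\ell_i)^2\le-cs(\ell_1-\ell_d)+O(s^2).\qquad∎$$

**Remark 3.3.** The Lie algebra $\mathfrak u$ lies in no proper semisimple subalgebra $\mathfrak s$. Otherwise $a_{-t}w_{\mathfrak s}\to0$ by the proof above, whereas the Gram determinant of the trace form is a $G$-invariant quadratic form that is nonzero at $w_{\mathfrak s}$. Also, a nontrivial horospherical subalgebra of dimension $\le k-1$ consists of matrices of rank $\le1$. These two facts justify the statement after Corollary 2.

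## 4. Local densities

Let $r$ be large. For a body $L$ and $x\in X$, put $L[x]=\exp(e^{-r}L)x$. Note that $y\in L[x]$ if and only if $x\in L[y]$.

For $v,w\in100e^{r/4}B$, the Campbell–Hausdorff formula gives
$$\exp(e^{-r}v)\exp(e^{-r}w)=\exp\big(e^{-r}(v+w+\xi)\big),\qquad\|\xi\|\ll e^{-r/2}.\tag{4.1}$$
In particular $\xi\in L/10$ for every $L\in\mathcal K_r$. Call $x$ *thick* if $x\in X_{e^{-r/2}}$. For thick $x$, the map $v\mapsto\exp(e^{-r}v)x$ is injective on $100e^{r/4}B$.

For a probability measure $\nu$ on $X$, $L\in\mathcal K_r$ and $p>0$, define
$$\theta_L(x)=\frac{\nu(L[x])}{|e^{-r}L|},\qquad D_p^r(\nu,L)=\frac1p\log\int\theta_L^p\,d\nu.$$
We have $\theta_L\le e^{2dr}$ everywhere and $\theta_L>0$ $\nu$-almost everywhere. The quantity $D_p^r$ is nondecreasing in $p$. It is also equivariant:
$$D_p^r(g_*\nu,gL)=D_p^r(\nu,L).\tag{4.2}$$

**Lemma 4.1.**

(a) *If $L\subset L'$ belong to $\mathcal K_r$, then $\int\theta_{L'}/\theta_L\,d\nu\ll1$.*

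(b) *If $L_1,L_2,L_+\in\mathcal K_r$, then*
$$\int_{\rm thick}\frac{\theta_{L_1}\theta_{L_2}}{\theta_{L_\cap}\theta_{L_+}}\,d\nu\ll1.$$

*Proof.* (a) Fix $y\in X$. By (B1) and (4.1), $L'[y]$ is covered by $O(|L'|/|L|)$ sets $O_i$ such that $O_i\subset L[x]$ for every $x\in O_i$. Hence
$$\int_{L'[y]}\frac{d\nu(x)}{\nu(L[x])}\ll\frac{|L'|}{|L|}.\tag{4.3}$$
Integrate with respect to $d\nu(y)$ and apply Fubini's theorem.

(b) By (B2), the integral is comparable to
$$\iiint\frac{\mathbf 1\{x\text{ thick},\ x\in L_1[y_1]\cap L_2[y_2]\}}{\nu(L_\cap[x])\,\nu(L_+[x])}\,d\nu(x)\,d\nu(y_2)\,d\nu(y_1).$$
Where the indicator is nonzero, (4.1) gives $y_2\in L_+[y_1]$ and $L_+[x]\supset(L_1+L_2)[y_1]$.

Fix $y_1,y_2$ and a thick point $x_0\in L_1[y_1]\cap L_2[y_2]$, if there is one. The intersection lies in $(3L_1)[x_0]\cap(3L_2)[x_0]$, which equals $(3L_\cap)[x_0]$ by injectivity. By (4.3), the integral of $1/\nu(L_\cap[x])$ over this set is $O(1)$. So the triple integral is
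$$\ll\int\frac{\nu(L_+[y_1])}{\nu((L_1+L_2)[y_1])}\,d\nu(y_1),$$
which is $O(1)$ by (a). ∎

## 5. Nearly full dimension

Let $\mu$ satisfy the hypotheses of Theorem 4. Let $\varepsilon>0$ be sufficiently small in terms of the pair $(a_t,U)$. Put
$$F_p(r)=\max\Big\{0,\ \sup_{0\le t\le T}\big(D_p^r(\mu_t,B)-\varepsilon t\big)\Big\}.$$
Then $F_p(r)\le2dr$.

**Proposition 5.1.** *Let $\Lambda=3^{\lceil4d/\varepsilon^2\rceil}$ and $0<q\le\min\{\varepsilon,\alpha/(20d)\}$. If $r$ is large in terms of $\varepsilon,q,\alpha,C_0$, and $r\le\varepsilon T/(4d)$, then*
$$F_{q/\Lambda}\big((1+\sqrt\varepsilon)r\big)\le F_q(r)+O(\varepsilon r).$$
*The implied constant depends only on the pair.*

*Proof.* We drop the superscript $r$. Put $K=600d$ and
$$\Phi_p(t,L)=D_p(\mu_t,L)-\frac KrP(L)-\varepsilon t,\qquad M(p)=\sup_{t\in[0,T],\ L\in\mathcal K_r}\Phi_p(t,L).$$
The function $M$ is nondecreasing and at most $2dr$.

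The body $e^{-\sqrt\varepsilon r}B$ at scale $r$ defines the same density as $B$ at scale $(1+\sqrt\varepsilon)r$. Its penalty is $P=d\varepsilon r^2/2$. Thus
$$F_{q/\Lambda}\big((1+\sqrt\varepsilon)r\big)\le\max\{0,M(q/\Lambda)\}+O(\varepsilon r).$$
We may therefore assume $M(q/\Lambda)\ge0$, and we must show that $M(q/\Lambda)\le F_q(r)+O(\varepsilon r)$.

**Step 1: an almost extremal body.** By the pigeonhole principle there is $p=3^iq/\Lambda$, with $i\ge0$ and $3p\le q$, such that $M(3p)\le M(p)+\varepsilon^2r/2$. Choose $(t,L)$ with $\Phi_p(t,L)\ge M(p)-\varepsilon^2r/2$. Then
$$\Phi_{3p}(t',L')\le\Phi_p(t,L)+\varepsilon^2r\qquad\text{for all }t'\in[0,T],\ L'\in\mathcal K_r.\tag{5.1}$$

Put $\nu=\mu_t$ and $\ell_j=\ell_j(L)$, and write $D_p(L')$ for $D_p(\nu,L')$. Since $\Phi_p(t,L)\ge-r$, we have $D_p(L)\ge-r$ and $\varepsilon t+KP(L)/r\le3dr$. Hence
$$J:=\int\theta_L^p\,d\nu\ge e^{-pr},\qquad t\le3T/4,\qquad|\ell_j|\le r/10.$$
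Every body used below lies between the balls of radii $e^{\pm(r/10+O(\varepsilon r))}$, and so belongs to $\mathcal K_r$.

Since $p\ge q/\Lambda$ and $r$ is large, terms $O(1/p)$ are at most $\varepsilon^2r$. Since $T\ge4dr$ and $p\le\alpha/(20d)$, we may also assume, using (N), that
$$C_0e^{2dr-T}\le e^{-2r},\qquad e^{-2pr}\le J/4,\qquad e^{4dpr}\,\nu\{x\text{ not thick}\}\le e^{-2pr}/16.\tag{5.2}$$

**Step 2: $L$ is almost $U$-invariant.** Let $u\in U(1)$. We have $(uL)[x]=u\cdot L[u^{-1}x]$. So (I) and (5.2) give $|\theta_{uL}(x)-\theta_L(u^{-1}x)|\le e^{-2r}$. Using (I) once more,
$$\int\theta_{uL}^p\,d\nu\ge J-e^{-2r}-e^{-2pr}\ge J/2.$$

Give $U(1)$ normalized Haar measure, and put $\Psi(u,u')=\int\theta_{uL}^p\theta_{u'L}^p\,d\nu$. By Cauchy–Schwarz,
$$\iint\Psi\,du\,du'=\int\Big(\int\theta_{uL}^p\,du\Big)^2d\nu\ge J^2/4.$$
As $\Psi\le e^{4dpr}$, the set $\Omega=\{\Psi\ge J^2/8\}$ has measure at least $J^2e^{-4dpr}/8\ge e^{-5dpr}$.

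Let $(u,u')\in\Omega$, and put $L_1=uL$, $L_2=u'L$. By (5.2), the thick points contribute at least $J^2/16$ to $\Psi(u,u')$. Hölder's inequality gives
$$\frac{J^2}{16}\le\Big(\int_{\rm thick}\Big(\frac{\theta_{L_1}\theta_{L_2}}{\theta_{L_\cap}\theta_{L_+}}\Big)^{3p}d\nu\Big)^{1/3}\Big(\int\theta_{L_\cap}^{3p}\,d\nu\Big)^{1/3}\Big(\int\theta_{L_+}^{3p}\,d\nu\Big)^{1/3}.$$
The first factor is $O(1)$ by Lemma 4.1(b), since $3p\le1$. Therefore
$$2D_p(L)\le D_{3p}(L_\cap)+D_{3p}(L_+)+O(1/p).$$
Adding the inequalities (5.1) for $(t,L_\cap)$ and $(t,L_+)$, we deduce
$$2P(L)-P(L_\cap)-P(L_+)\le O(\varepsilon^2r^2).$$

Since $u,u'$ are bounded, $P(L_i)=P(L)+O(r)$. Lemma 3.1 now gives $\log(|L|/|L_\cap|)\ll\varepsilon r$. By (B1),
$$uL\subset e^{O(\varepsilon r)}L_\cap\subset e^{O(\varepsilon r)}u'L\qquad\text{for all }(u,u')\in\Omega.$$

Fix $u'$ for which the slice of $\Omega$ has measure at least $e^{-5dpr}$. Fix a constant $\rho$ with $U(1)U(1)\subset U(\rho)$. Apply the Remez inequality to the polynomial $v\mapsto\operatorname{Ad}(u'^{-1}\exp v)$ on $\mathfrak u\cap\rho B$, using the operator norm defined by $L$. Since $p\le\varepsilon$, this polynomial has norm at most $e^{O(\varepsilon r)}$ on all of $\mathfrak u\cap\rho B$. So, for a constant $C_1\ge1$ depending only on the pair,
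$$uL\subset e^sL\quad\text{for all }u\in U(1),\qquad\text{where }s=C_1\varepsilon r.$$

**Step 3: $L$ is almost a ball.** We have $t+s\le T$. Apply (5.1) to $(t+s,a_{-s}L)$. By (4.2),
$$D_{3p}(\mu_{t+s},a_{-s}L)=D_{3p}(L)\ge D_p(L).$$
Hence $P(L)-P(a_{-s}L)\le\frac rK(\varepsilon s+\varepsilon^2r)\ll\varepsilon^2r^2$. Lemma 3.2 yields
$$\ell_1-\ell_d\ll\varepsilon r.\tag{5.3}$$

**Step 4: the ball is not too small.** We claim that $\ell_d\ge-O(\varepsilon r)$.

Fix a unit vector $N\in\mathfrak u$, and let $b$ be the largest number with $bN\in L$. If $b\ge1$, the claim follows from (5.3). So suppose $b<1$. Then $\ell:=\ell_d<0$. Put
$$L'=2(L+[-1,1]N).$$
This body is covered by $O(1/b)$ translates of $4L$, so $|L'|\ll|L|/b$.

Let $x$ be thick, and consider the sets $\exp(4ibe^{-r}N)\,L[x]$ for integers $0\le i\le1/(4b)$. By (4.1), the $i$-th set lies in $\exp\big(e^{-r}(4ibN+\tfrac32L)\big)x$. So these sets are disjoint and contained in $L'[x]$. By (I), each has measure at least $\nu(L[x])-C_0e^{-T}$. Therefore
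$$\theta_L(x)\le O(\theta_{L'}(x))+e^{-2r}\qquad\text{for thick }x.$$
With (5.2), this gives $D_p(L')\ge D_p(L)-O(1/p)$. Then (5.1) gives $P(L)-P(L')\le O(\varepsilon^2r^2)$.

On the other hand, by (5.3), the logarithmic semi-axes of $L$ and $L'$ are $(\ell,\ell,\dots,\ell)$ and $(0,\ell,\dots,\ell)$, up to errors $O(\varepsilon r)$. The values of $P$ at these two vectors are $\frac d2\ell^2$ and $(\frac d2-\frac1{2d})\ell^2$. Hence
$$\frac{\ell^2}{2d}\ll\varepsilon r|\ell|+\varepsilon^2r^2,$$
which proves the claim.

**Step 5: conclusion.** By Step 4, there is a constant $C_2\geq0$ such that $L''=e^{C_2\varepsilon r}L$ contains $B$. Clearly $\theta_L\le e^{dC_2\varepsilon r}\theta_{L''}$. By Cauchy–Schwarz and Lemma 4.1(a),
$$\int\theta_{L''}^p\,d\nu\le\Big(\int(\theta_{L''}/\theta_B)^{2p}d\nu\Big)^{1/2}\Big(\int\theta_B^{2p}\,d\nu\Big)^{1/2}\ll\Big(\int\theta_B^{2p}\,d\nu\Big)^{1/2}.$$
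Thus $D_p(L)\le D_q(B)+O(\varepsilon r)$. Since $P\ge0$,
$$M(q/\Lambda)\le\Phi_p(t,L)+\varepsilon^2r\le D_q(\mu_t,B)-\varepsilon t+O(\varepsilon r)\le F_q(r)+O(\varepsilon r).\qquad∎$$

**Corollary 5.2.** *For every $\beta>0$ there are $c,p\in(0,1)$, depending only on the pair, $\alpha$ and $\beta$, with the following property. If $T$ is large in terms of these data and $C_0$, and $R=cT$, then $\theta(x)=e^{dR}\mu(\exp(e^{-R}B)x)$ satisfies*
$$\int\theta^p\,d\mu\le e^{p\beta R}.$$

*Proof.* Put $R=\varepsilon T/(4d)$ and $q=\min\{\varepsilon,\alpha/(20d)\}$. Let $l$ be the least integer with $(1+\sqrt\varepsilon)^{-l}\le\sqrt\varepsilon$. Put $r_i=(1+\sqrt\varepsilon)^{i-l}R$ and $p=q\Lambda^{-l}$.

Apply Proposition 5.1 with the parameters $(q\Lambda^{-i},r_i)$ for $0\le i<l$. This gives
$$D_p^R(\mu,B)\le F_p(R)\le2dr_0+O\Big(\varepsilon\sum_{i<l}r_i\Big)\ll\sqrt\varepsilon\,R.$$
The implied constant does not depend on $\varepsilon$. Choose $\varepsilon$ small in terms of $\beta$. ∎

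## 6. Proof of Theorem 4

Implied constants may now depend also on $\alpha$ and $C_0$. We may assume that $T$ is large, that $\psi$ is real with $\int_X\psi=0$, and that $\|\psi\|_{\rm Lip}\le1$.

Apply Corollary 5.2 with $\beta=\kappa_0/(8d)$. Fix a unit vector $N\in\mathfrak u$, put $S=e^{R/(2d)}$, and define
$$\psi_S(x)=\frac1S\int_0^S\psi(\exp(sN)x)\,ds.$$
Then
$$\Big|\int\psi\,d\mu-\int\psi_S\,d\mu\Big|\ll Se^{-T}\le e^{-T/2},\qquad\|\psi_S\|_{L^2(m_X)}\ll S^{-\kappa_0},\qquad\|\psi_S\|_{\rm Lip}\ll e^{R/2}.$$
The first bound follows by iterating (I) at $t=0$. The second follows from (2.1) and $\|\exp(sN)\|\gg1+|s|$. The third follows from $\|\operatorname{Ad}\exp(sN)\|\ll S^d$ for $0\le s\le S$.

Let $\mathcal G=\{x\in X_{e^{-R/2}}:\theta(x)\le e^{2\beta R}\}$. By Markov's inequality and (N),
$$\mu(X\setminus\mathcal G)\ll e^{-p\beta R}+e^{-\alpha R/2}.$$

Put $\mathcal O=\exp(e^{-R}B/3)$. If $x\in\mathcal G\cap\mathcal Oy$, then $\mathcal Oy\subset\exp(e^{-R}B)x$. Hence $\mu(\mathcal G\cap\mathcal Oy)\le e^{(2\beta-d)R}$ for every $y\in X$.

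For $x\in\mathcal G$ we have $m_X(\mathcal Ox)\asymp e^{-dR}$, and so
$$|\psi_S(x)|\ll e^{-R/2}+e^{dR}\int_{\mathcal Ox}|\psi_S|\,dm_X.$$
Integrating over $\mathcal G$ and applying Fubini's theorem,
$$\int_{\mathcal G}|\psi_S|\,d\mu\ll e^{-R/2}+e^{2\beta R}S^{-\kappa_0}\ll e^{-\kappa_0R/(4d)}.$$
Since $|\psi_S|\le1$ and $R=cT$, the theorem follows. ∎

## 7. The upper bounds

**Proposition 7.1.** *Let $(a_t,U)$ be expanding. There is $\gamma\in(0,1]$ with the following property. Let $f$ be regular on a connected unipotent group $W$. Let $g\in G$ and $R>0$ be such that $\operatorname{Ad}(g^{-1})$ maps $\mathfrak u$ into $\mathfrak w$ with norm at most $1/R$. Then for all $z\in X$,*
$$\mathcal E_f(g,z)\ll_f\min\{R,\Delta_W(g,z)\}^{-\gamma}.$$

*Proof.* The positive and negative parts of $f$ are regular, so we may assume $f\ge0$ and $\int f=1$. Let $\mu$ be the image of $f\,dh$ under $h\mapsto ghz$.

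Choose $b$ so that, for $t\geq 0$, $a_{\pm t}$ has norm at most $e^{bt}$ on $\mathfrak g$ and on $\bigwedge\mathbb R^k$. Define $T$ by $e^{(b+1)T}=\min\{R,\Delta_W(g,z)\}$. If $T<1$ the bound is trivial. Otherwise let $t\in[0,T]$.

For $v\in\mathfrak u\cap B$ we have $\exp(v)a_{-t}g=a_{-t}g\exp(v')$, where $v'=\operatorname{Ad}(g^{-1}a_t)v\in\mathfrak w$ has norm at most $e^{-T}$. Regularity of $f$ gives (I).

Also $\Delta_W(a_{-t}g,z)\ge e^{-bT}\Delta_W(g,z)\ge1$. So (2.2), applied to a ball containing the support of $f$, gives (N).

In both conditions $C_0$ depends only on $f$, and $\alpha$ depends only on $k$. Apply Theorem 4. ∎

### The examples are expanding

In a finite-dimensional $\mathfrak{sl}_2$-module, a weight vector killed by the raising operator has nonnegative integer weight. If that weight is zero, the vector is killed by all of $\mathfrak{sl}_2$.

*The groups $H_\Sigma$.* Put $Z_{ij}=E_{ii}-E_{jj}$ and $Z=\sum_{(i,j)\in\Sigma}Z_{ij}$. For $(i,j)\in\Sigma$, the eigenvalue of $\operatorname{ad}Z$ on $E_{ij}$ is $\deg i+\deg j>0$.

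In any representation, the space of $H_\Sigma$-fixed vectors is invariant under the diagonal group. On this space the joint eigenvalues of the $Z_{ij}$, $(i,j)\in\Sigma$, are nonnegative integers. So a fixed eigenvector of $Z$ with eigenvalue $\le0$ is killed by all these $Z_{ij}$, and hence by all $E_{ij}$ and $E_{ji}$ with $(i,j)\in\Sigma$. These matrices generate $\mathfrak g$, because the graph is connected. This proves (E).

*The two-dimensional group.* Put $Z=\operatorname{diag}(k-1,k-3,\dots,1-k)$ and $N^-=\sum_ii(k-i)E_{i+1,i}$. Then $(N,Z,N^-)$ is an $\mathfrak{sl}_2$-triple, and $[Z,N^2]=4N^2$.

A vector as in (E) is killed by $N$, $N^-$ and $N^2$. It is therefore killed by
$$[N^-,[N^-,N^2]]=3Z^2-(k^2-1)I.$$
This diagonal matrix acts on $E_{i,i+1}$ with eigenvalue $12(k-2i)$, and these eigenvalues are distinct. So together with $N$ and $N^-$ it generates all $E_{i,i+1}$ and $E_{i+1,i}$, and hence $\mathfrak g$. This proves (E).

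### Proof of the upper bound in Theorem 1

Choose $i_0\le m<j_0$ with $t_{i_0},t_{j_0}\ge|\mathbf t|/k$. Let $\Sigma$ consist of the pairs $(i,j)$, $i\le m<j$, with $i=i_0$ or $j=j_0$. This graph is connected, and there are finitely many possibilities for it.

For $(i,j)\in\Sigma$, $\operatorname{Ad}(g_{\mathbf t})$ multiplies $E_{ij}$ by $e^{t_i+t_j}\ge e^{|\mathbf t|/k}$. So Proposition 7.1 applies with $U=H_\Sigma$, $W=H$ and $R=e^{|\mathbf t|/k}$.

Write $\Delta=\Delta_H(g_{\mathbf t},z)$. The lattice $z$ has a nonzero vector of length $O(1)$, so $\Delta\ll e^{|\mathbf t|}$. If $\Delta\ge1$, it follows that $\min\{R,\Delta\}\gg\Delta^{1/k}$, which gives the bound. If $\Delta<1$, the bound is trivial. ∎

### Proof of Theorem 3

We use an observation of Shah [Sh]. Let $\pi$ be the orthogonal projection of $\bigwedge^j\mathbb R^k$, $0<j<k$, onto the $U$-fixed vectors. The kernel of the seminorm $w\mapsto\sup_{u\in U(1)}\|\pi(uw)\|$ is $U$-invariant, because $U(1)$ is Zariski dense in $U$. This kernel contains no nonzero $U$-fixed vector, so it is zero. The seminorm is therefore a norm.

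A positive diagonal matrix $g$ normalizing $U$ is self-adjoint and preserves the $U$-fixed vectors, so it commutes with $\pi$. Consequently
$$\Delta_U(g,z)\gg\sigma(g)\lambda(z),\tag{7.1}$$
where $\sigma(g)$ is the least eigenvalue of $g$ on the $U$-fixed vectors in these exterior powers.

1. By (E), $\sigma(a_t)\ge e^{ct}$ for some $c>0$. After decreasing $c$, we may take $R=e^{ct}$ in Proposition 7.1, with $W=U$ and $g=a_t$. Now use (7.1) and $\lambda(z)\ll1$.

2. Apply Proposition 7.1 in the same way, with base point $a_{-t}z$ and with $f$ the normalized indicator of $U(1)$. We have
$$\Delta_U(a_t,a_{-t}z)=\inf_{w\in\mathcal P(z)}\sup_{u\in U_t}\|uw\|.$$
By Minkowski's theorem this is $\ll R^{C}$ for a constant $C$. The claim follows after decreasing $\gamma$.

3. Here $\log g_{\mathbf t}=\sum c_{ij}Z_{ij}$. On the $H_\Sigma$-fixed vectors in the exterior powers, the joint eigenvalues of the $Z_{ij}$ are nonnegative integers, not all zero. Hence $\sigma(g_{\mathbf t})\ge e^t$. Apply Proposition 7.1 with $R=e^t$, and use (7.1). ∎

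## 8. The lower bound and the Diophantine criterion

For $w\in\bigwedge^j\mathbb R^k$, let $w_I$, $|I|=j$, denote its standard coordinates.

### Proof of the lower bound in Theorem 1

Put $D=1+\Delta_H(g_{\mathbf t},z)$. Choose $w\in\mathcal P(z)$, of degree $j$, with $\sup_{h\in H(1)}\|g_{\mathbf t}hw\|\le D$. Since $g_{\mathbf t}u_Yw$ is a polynomial in $Y$ of bounded degree, $\|g_{\mathbf t}hw\|\ll_fD$ on the support of $f$.

Let $I=\{k-j+1,\dots,k\}$. The $I$-coordinate is invariant under upper triangular unipotent matrices. So $b=(g_{\mathbf t}hw)_I$ does not depend on $h\in H$.

Suppose that $g$ lies in a fixed compact neighbourhood of the identity, and that $g\mathbb Z^k\in g_{\mathbf t}(\operatorname{supp}f)z$. Then there is a vector
$$\omega\in\textstyle\bigwedge^j\mathbb Z^k,\qquad0<\|\omega\|\le C_fD,\tag{8.1}$$
with $(g\omega)_I=b$.

Near the identity, the entries of $g$ other than $g_{11}$ are coordinates on $G$. Fix a small cube in these coordinates. Since $1\notin I$, the function $(g\omega)_I$ is a nonzero homogeneous polynomial of degree $j$ in these coordinates, with integer coefficients. So the supremum of $|(g\omega)_I-b|$ on the cube is $\gg1$, uniformly in $\omega$ and $b$. By the Remez inequality, the subset of the cube where $|(g\omega)_I-b|\le\eta$ has measure $O(\eta^{1/k})$.

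There are $O_f(D^{2^k})$ vectors as in (8.1). So if $\eta=c_fD^{-k2^k}$ with $c_f$ small, some $g_0$ in the cube satisfies $|(g_0\omega)_I-b|>\eta$ for all of them.

Let $\rho=c_f'\eta/D$ with $c_f'$ small. If $\operatorname{dist}(g,g_0)<\rho$, then $(g\omega)_I\ne b$ for every $\omega$ as in (8.1). Hence the ball of radius $\rho$ about $x_0=g_0\mathbb Z^k$ is disjoint from $g_{\mathbf t}(\operatorname{supp}f)z$. Testing against $\psi=\frac12(\rho-\operatorname{dist}(\cdot,x_0))_+$ gives
$$\mathcal E_f(g_{\mathbf t},z)\gg\Big|\int f\Big|\,\rho^{d+1}\gg_fD^{-A},\qquad A=k^2(k2^k+1).\qquad∎$$

### Proof of Corollary 2

Write $[m]=\{1,\dots,m\}$. Let $w\in\mathcal P(z)$ have degree $j\le m$, and put $\mathcal N(w)=\sup_{h\in H(1)}\|g_{\mathbf t}hw\|$.

For $I'\subset[m]$ with $|I'|=j$,
$$(u_Yw)_{I'}=\sum_{I:\ I\cap[m]\subset I'}\pm\,w_I\det Y_{I'\setminus I,\ I\setminus[m]},$$
where the columns of $Y$ are indexed by $m+1,\dots,k$. Distinct minors have no monomial in common. So
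$$\mathcal N(w)\gg|w_I|\exp\Big(\sum_{i\in I'}t_i\Big)\qquad\text{whenever }I\cap[m]\subset I'\subset[m],\ |I|=|I'|=j.\tag{8.2}$$
Choosing $I$ with $|w_I|$ maximal gives
$$\mathcal N(w)\gg e^{\lfloor\mathbf t\rfloor}\|w\|.\tag{8.3}$$

By Minkowski's theorem, the subspace represented by $w$ contains a vector $v\in z$ with $0<\|v\|\ll\|w\|^{1/j}\ll_z\|w\|$. Choose $i_0\le m$ with $t_{i_0}\ge|\mathbf t|/k$. Some $l\in\{i_0,m+1,\dots,k\}$ satisfies $|v_l|\ge\delta(v)/k$.

The ratio $\sum_{I\ni l}w_I^2/\|w\|^2$ is the squared length of the projection of $e_l$ to this subspace. It is therefore at least $v_l^2/\|v\|^2$. So $|w_I|\gg_z\delta(v)$ for some $I\ni l$. For this $I$, the set $I'$ in (8.2) can be chosen to contain $i_0$. Together with (8.3), this gives
$$\mathcal N(w)\gg_z\|v\|+e^{|\mathbf t|/k}\delta(v).\tag{8.4}$$

Now let $j>m$. The Hodge star maps $\mathcal P(z)$ isometrically onto $\mathcal P(z^*)$ and intertwines $g$ with its inverse transpose. This exchanges the roles of the two blocks and replaces $j$ by $k-j<n$. So (8.3) still holds, and (8.4) holds for some nonzero $v\in z^*$, with $\delta^*$ in place of $\delta$.

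Part 1 follows from (8.3) and Theorem 1. If $z$ is irrational, then (8.4) and the discreteness of $z$ and $z^*$ show that $\Delta_H(g_{\mathbf t},z)\to\infty$ as $|\mathbf t|\to\infty$. If $z$ is Diophantine with exponent $\kappa$, then (8.4) gives
$$\Delta_H(g_{\mathbf t},z)\gg_ze^{|\mathbf t|/(k(1+\kappa))}.$$
By Theorem 1, this proves the "if" statements in parts 2 and 3.

Conversely, let $v\in z\setminus\{0\}$, and let $i\le m$ attain the minimum in $\delta(v)$. Take $t_i=t_k=\tau$, with all other weights zero. Then
$$\Delta_H(g_{\mathbf t},z)\ll\|v\|+e^\tau\delta(v).$$
If $\delta(v)=0$, the lower bound in Theorem 1 shows that the error does not tend to zero as $\tau\to\infty$. Suppose instead that $0<\delta(v)<1$ and that the error is $O(e^{-\gamma'|\mathbf t|})$. Taking $e^\tau=1/\delta(v)$ gives $1+\|v\|\gg\delta(v)^{-\gamma'/A}$, which is the Diophantine condition for $v$. The same argument applies to $z^*$ by duality. ∎
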